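\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\bS}{\mathbb S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cO}{\mathcal O}
\newcommand{\eps}{\varepsilon}

\title[A Bernstein problem for travelling waves]{A Bernstein problem for travelling waves of the Allen--Cahn equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider solutions of
\[
\Delta u+c\,u_z+u-u^3=0\qquad\text{in }\R^N\times\R,\qquad c>0,
\]
which increase in $z$ from $-1$ to $1$. They are the diffuse counterparts of entire translating graphs. For $N\le7$ we prove that such a wave either collapses at infinity onto a hyperplane, or is rotationally symmetric about an affine subspace and has a nodal graph asymptotic to a convex quadratic form. Nothing is assumed about energy, curvature or multiplicity. The dimension is sharp: for every $N\ge8$ and every speed we construct a wave with non-convex level sets whose blow-down is Simons' cone.
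\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and statement of the main results}

A travelling wave of the equation $U_t=\Delta U+U-U^3$ in $\R^{N+1}$ is a solution of the form $u(x,z-ct)$, with $x\in\R^N$ and $c>0$. Its profile solves
\begin{equation}\label{TW}
\Delta u+c\,u_z+u-u^3=0 .
\end{equation}
We call an entire solution a \emph{monotone wave} if
\begin{equation}\label{mono}
u_z>0,\qquad \lim_{z\to\pm\infty}u(x,z)=\pm1\quad\text{for every }x\in\R^N .
\end{equation}
Its nodal set is then an entire graph $z=G(x)$. At large scales a transition layer moves by mean curvature, so the geometric counterpart of a monotone wave is an entire translating graph.

For translating graphs, convexity holds when $N=2$ by Spruck and Xiao \cite{SX}. Wang \cite{Wang} proved that convex entire translators are radial when $N=2$, but not in general when $N\ge3$. D\'avila, del Pino and Wei \cite{DPW} have recently shown that convexity fails for $N\ge8$. For \eqref{TW}--\eqref{mono} with $c=0$ one has De Giorgi's problem, and the same threshold appears: solutions are planar for $N\le7$ by Savin \cite{Savin}, and need not be for $N\ge8$ by del Pino, Kowalczyk and Wei \cite{PKW1}.

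Much less is known when $c>0$. There are no planar monotone waves, because the two wells have equal depth. Chen, Guo, Hamel, Ninomiya and Roquejoffre \cite{CGHNR} constructed axially symmetric waves of every speed, with $G$ asymptotic to a paraboloid if $N\ge2$ and of exponential growth if $N=1$. Gui \cite{Gui} proved that monotone waves are even when $N=1$. Taniguchi \cite{Tan} showed that axial symmetry can fail in higher dimensions. The waves with non-convex fronts in \cite{PKW2} are not monotone. This leaves open which shapes and symmetries \eqref{mono} forces, and whether the answer changes at the Bernstein dimension. We prove the following two results.

\begin{theorem}\label{thmA}
Let $2\le N\le7$ and let $u$ be a monotone wave. Then one of the following holds.
\begin{enumerate}
\item[(i)] There is $k\in\{1,\dots,N-1\}$ such that, after a rigid motion of $\R^N$ and with $x=(x',x'')\in\R^{k+1}\times\R^{N-1-k}$,
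\[
u=u(|x'|,x'',z),\qquad G(x)=\frac{c}{2k}|x'|^2+o(|x|^2)\quad\text{as }|x|\to\infty .
\]
\item[(ii)] The wave is \emph{collapsed}: every sequence $R\to\infty$ has a subsequence along which $R^{-2}G(Rx)\to+\infty$ locally uniformly outside a hyperplane.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thmB}
Let $N=8$ and $c>0$, and write $x=(x',x'')\in\R^4\times\R^4$. There is a monotone wave such that $G$ is bounded above by a polynomial and, as $R\to\infty$,
\[
R^{-2}G(Rx)\to+\infty\ \text{ if }|x'|>|x''|,\qquad \limsup R^{-2}G(Rx)\le0\ \text{ if }|x'|<|x''| .
\]
None of its level sets is convex. Adding flat variables, Theorem~\ref{thmA} fails for every $N\ge8$.
\end{theorem}

Every case in Theorem~\ref{thmA} occurs, as one sees by adding flat variables to the waves of \cite{CGHNR}. A bound $G\le C(1+|x|^2)$ excludes (ii). In $\R^3$, the theorem says that collapsing is the only obstruction to axial symmetry. The symmetry in (i) is exact, while the convexity is asymptotic. We do not prove that $G$ itself is convex, and we do not classify collapsed waves.

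We now describe the proofs. A monotone wave minimizes the unweighted energy with respect to upward perturbations. This is the diffuse form of the one-sided minimization in White's theory of mean convex flows \cite{Wh1,Wh2}. It excludes junctions in the blow-down and controls hidden multiplicity. The blow-down is a self-shrinker and is unstable. However, its product with a line becomes stable after an exponential weight is put on the line, and so Wickramasekera's regularity theorem applies. For $N\le7$ only round cylinders and a double hyperplane remain.

To pass from a cylindrical blow-down to exact symmetry, we improve approximate rotation fields from one scale to the next. The scheme is that of Brendle and Choi \cite{BC}; for mean curvature flows asymptotic to general cylinders see \cite{DZ,BL}. The new difficulty is that the wave may contain unbounded regions in which it is not close to any sharp interface. We control these with the subsolution $|\nabla u|$ of the linearized equation.

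The wave of Theorem~\ref{thmB} is obtained without matched expansions, and $c$ need not be small. As in the work of Jerison and Monneau \cite{JM} and Liu, Wang and Wei \cite{LWW} for $c=0$, we take a limit of solutions in bounded cylinders. Their boundary values cross Simons' cone at an adjustable rate. We select the rate at which a scale-invariant speed of the interface reaches a small threshold. Two explicit barriers show that this happens at bounded distance from the axis, and that the limiting interface never comes to rest.

The main external inputs are the convergence theorem of Ilmanen, Soner and Tonegawa, the regularity theorems of Brakke, Wickramasekera and Nguyen--Wang, the classification of mean convex shrinkers, and the stationary solutions of Pacard and Wei. The construction in \cite{DPW} is not used.

Section~\ref{sec:limits} classifies blow-downs. Section~\ref{sec:layer} treats the transition layer and the linearized equation near a smooth limit. Theorems~\ref{thmA} and~\ref{thmB} are proved in Sections~\ref{sec:sym} and~\ref{sec:exist}. Appendix~\ref{app} contains the computations on invariant minimal hypersurfaces.

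\section{Limit flows and the blow-down}\label{sec:limits}

\subsection{Notation and one-sided minimality}

We write $X=(x,z)$, $f(u)=u-u^3$, $W(u)=\frac14(1-u^2)^2$, and
\[
g(s)=\tanh(s/\sqrt2),\qquad e(u)=\tfrac{3}{2\sqrt2}\big(\tfrac12|\nabla u|^2+W(u)\big),\qquad L=\Delta+c\,\partial_z+f'(u).
\]
Thus $g$ has unit energy. The nodal set is $\Gamma$. Its normal is $\nu=\nabla u/|\nabla u|$, with vertical component $\nu_z$. Its second fundamental form is $A$, and $H=-\operatorname{div}\nu$. We put $\|X\|=|x|+|z|^{1/2}$ and $Q_R(X)=\{Y:\|Y-X\|<R\}$. Constants may depend on $N$ and $c$.

A solution of \eqref{TW} in an open set, with $|u|\le1$ and $u_z\ge0$, is \emph{admissible} if $\int (e(u+\psi)-e(u))\ge0$ for every compactly supported Lipschitz $\psi\ge0$. This property passes to locally uniform limits. Comparison with a function equal to $1$ on $B_{R-1}$ gives
\begin{equation}\label{energy}
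\int_{B_R}e(u)\le CR^N\qquad\text{whenever $B_{R+1}$ lies in the domain.}
\end{equation}

\begin{lemma}\label{adm}
Every monotone wave is admissible.
\end{lemma}

\begin{proof}
In a bounded smooth domain, let $v$ minimize the energy among functions $v\ge u$ with the boundary values of $u$. Then $v$ is continuous, $v<1$, and $\Delta v+f(v)=0$ in $\{v>u\}$. For $s>0$ the translates $u_s=u(\cdot+se_z)$ satisfy $u_s>u$ and $\Delta u_s+f(u_s)<0$. They exceed $v$ when $s$ is large. As $s$ decreases, a first contact would lie in $\{v>u\}$, which is impossible. Hence $v=u$.
\end{proof}

\subsection{Limit flows}

Let $u_j$ be admissible and $R_j\to\infty$. The \emph{rescalings by $R_j$ about $X_j$} are
\[
U_j(X,t)=u_j(X_j+R_jX-cR_j^2t\,e_z).
\]
They solve $\partial_tU_j=\Delta U_j+R_j^2f(U_j)$, and their energy measures $R_je(u_j)\,dX$ are locally bounded by \eqref{energy}. We use the following theorem \cite{Ilm,Son,Ton}; for the parity see also \cite{TT}.

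\emph{Along a subsequence, the energy measures converge to an integral Brakke flow $\mu_t$, and $U_j\to\pm1$ locally uniformly outside its space-time support. For a.e.\ $t$, $U_j(\cdot,t)\to1-2\chi_{O_t}$ in $L^1_{\rm loc}$, and the multiplicity of $\mu_t$ is odd a.e.\ on the reduced boundary of $O_t$ and even a.e.\ elsewhere.}

Since $U_j(X+se_z,t)=U_j(X,t-s/(cR_j))$, the limit is independent of $z$. We regard it as a flow of hypersurfaces in $\R^N$ and call it a \emph{limit flow}. The point $X_j+(x,z)$ has rescaled position $(x/R_j,-z/(cR_j^2))$, so larger heights are earlier times. The negative phase $O_t$ increases with $t$. By a diagonal argument, tangent flows and blow-downs of limit flows are limit flows.

\begin{lemma}\label{limitprops}
Limit flows have the following properties.
\begin{enumerate}
\item[(a)] For a.e.\ $t$ and all compactly supported Lipschitz $\zeta\ge0$,
\begin{equation}\label{OM}
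\int\zeta\,d\mu_t\le\int_{O_t}|\nabla\zeta| .
\end{equation}
\item[(b)] Where $O_t$ does not depend on $t$, the measure $\mu_t$ is stationary for a.e.\ $t$ and nonincreasing in $t$.
\item[(c)] If a tangent flow at a point is a multiplicity one hyperplane for $t<0$, then the flow is smooth in a full space-time neighborhood of that point.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $D\subset\R^{N+1}$ be bounded and smooth. Let $w_j$ be the usual transition from $1$ inside $D$ to $-1$ outside, with energy tending to $\mathcal H^N(\partial D)$. By admissibility, $\max(U_j,w_j)$ has at least the energy of $U_j$. Hence $\min(U_j,w_j)$ has at most the energy of $w_j$. Lower semicontinuity gives $\mu_t(D)+\mathcal H^N(\partial D\setminus O_t)\le\mathcal H^N(\partial D)$, in the sense of inner traces. Apply this to $D=\{\zeta>s\}$, integrate in $s$, and remove the variable $z$ with a long cutoff.

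(b) The time-integrated first variation along a field $\xi$ is a constant multiple of $\lim\iint R_j^{-1}\partial_tU_j\,\nabla U_j\cdot\xi$. Here $R_j^{-1}|\nabla U_j|\le C$. Also $\iint|\partial_tU_j|\to0$, because $\partial_tU_j\le0$ and the phases do not move. Monotonicity of $\mu_t$ then follows from Brakke's inequality.

(c) By parity the two sides of the hyperplane carry opposite phases. The support stays in the hyperplane for $t\ge0$, so both phases persist. The tangent flow is therefore the multiplicity one hyperplane for all $t$, and Brakke's theorem \cite{Bra,KT} applies.
\end{proof}

\subsection{Stationary and self-similar limits}

A \emph{slice} is a pair $(V,O)=(\mu_t,O_t)$ for which the parity property and \eqref{OM} hold. Both properties pass to varifold limits with locally bounded first variation; for parity this is proved in \cite{Wh3}.

\begin{proposition}\label{shrinkers}
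Let $(V,O)$ be a slice such that $V$ is stationary or satisfies $\mathbf H=-x^\perp/2$. Then its singular set has dimension at most $N-8$, and is empty if $N\le7$.

If $N\le7$ and $V$ is a nonzero shrinker in $\R^N$, then it is one of the following:
\begin{itemize}
\item a multiplicity one cylinder $\bS^k_{\sqrt{2k}}\times\R^{N-1-k}$ with $k\ge1$, with $O$ outside;
\item a multiplicity one hyperplane;
\item a multiplicity two hyperplane, with $O$ on both sides.
\end{itemize}
\end{proposition}

\begin{proof}
We use Wickramasekera's theorem \cite{Wic} in the following form. A stationary integral $n$-varifold in a Riemannian $(n+1)$-manifold has singular set of dimension at most $n-7$, provided its regular part is stable and no tangent cone consists of three or more distinct half-hyperplanes with a common boundary.

\emph{1. There are no junctions.} The cross-section of such a cone consists of at least three rays, with unit directions $e_i$ and multiplicities $m_i$, where $\sum m_ie_i=0$. Every sector therefore has angle $\alpha<\pi$. Suppose $p$ sectors belong to $O$. By parity, $m_i$ is at least the number of these sectors adjacent to the $i$th ray. Thus $\sum m_i\ge2p$. On the other hand, \eqref{OM} applied to the polygon with vertices $e_i$ bounds $\sum m_i$ by the sum of $2\sin(\alpha/2)$ over the $p$ sectors. This is a contradiction.

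\emph{2. The regular part.} At a regular point, \eqref{OM} bounds the multiplicity by the number of sides lying in $O$. Parity gives equality. Apply \eqref{OM} to the region between the hypersurface and a small normal graph. It shows that area does not decrease under deformations into $O$. Thus the mean curvature is nonnegative with respect to each normal pointing into $O$, and it vanishes where the multiplicity is two. On a component with $H\equiv0$ we also obtain
\begin{equation}\label{stab}
\int|A|^2\varphi^2\le\int|\nabla\varphi|^2 .
\end{equation}
This proves the regularity assertion for stationary $V$.

\emph{3. Shrinkers.} Put $\gamma=e^{-|x|^2/4}$. On the regular part,
\[
\Delta H-\tfrac12x\cdot\nabla H+(|A|^2+\tfrac12)H=H .
\]
Hence on each component either $H>0$ or $H\equiv0$. In both cases
\begin{equation}\label{almost}
\int(|A|^2+\tfrac12)\varphi^2\gamma\le\int(|\nabla\varphi|^2+N\varphi^2)\gamma .
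\end{equation}
In the first case, multiply the equation by $\varphi^2\gamma/H$ and integrate. In the second, insert $\varphi\gamma^{1/2}$ in \eqref{stab} and use that $x$ is tangent.

The product $V\times\R$ is stationary for the area with weight $\gamma e^{2\sqrt Nz}$, which is the area of a conformal metric. We have $\int\varphi_z^2e^{2\sqrt Nz}\,dz\ge N\int\varphi^2e^{2\sqrt Nz}\,dz$. Together with \eqref{almost}, this says that the regular part of $V\times\R$ is stable in that metric. Hence $\operatorname{sing}V\times\R$ has dimension at most $N-7$.

If $N\le7$, each component of $V$ is a smooth embedded mean convex shrinker with polynomial volume growth. By \cite[Theorem 0.17]{CM} it is a round cylinder or a hyperplane through the origin. Any two of these intersect, so there is only one. The multiplicities were found in Step 2.
\end{proof}

\subsection{The blow-down}

Entire solutions of \eqref{TW} with $|u|\le1$ satisfy Modica's inequality $|\nabla u|^2\le2W(u)$. Indeed, $P=|\nabla u|^2-2W$ satisfies $\Delta P+cP_z=2|\nabla^2u|^2-2W'(u)^2$, so the proof in \cite{Mod} applies unchanged. By Ilmanen's monotonicity formula \cite{Ilm},
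\begin{equation}\label{gauss}
\Theta(X_0,\rho)=\int(4\pi\rho^2)^{-N/2}e^{-|X|^2/4\rho^2}\,e(u)(X_0+X+c\rho^2e_z)\,dX
\end{equation}
is then nondecreasing in $\rho$. For admissible $u$, its limit $\Theta(u)$ is finite and independent of $X_0$. It bounds the Gaussian ratios of all limit flows of $u$. Every blow-down, that is, every limit flow with fixed center, is self-similar for $t<0$ with Gaussian area $\Theta(u)$.

Nguyen and Wang \cite[Theorem 1.1]{NW} proved the following for solutions satisfying Modica's inequality. If $|u|$ is bounded away from $1$ at the center of a large parabolic cylinder, and the energy there is sufficiently close to that of one flat layer, then the intermediate level sets are graphs with scale-invariant $C^{2,\alpha}$ bounds in a smaller cylinder. Letting the scale tend to infinity gives the only consequence that we need.

\begin{lemma}\label{flat}
An entire admissible solution which has a multiplicity one hyperplane as a blow-down equals $g(\mathbf e\cdot x+a)$, for some unit vector $\mathbf e\in\R^N$ and some $a\in\R$.
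\end{lemma}

\begin{proposition}\label{blowdown}
Let $N\le7$ and let $u$ be a monotone wave which is not collapsed. Then $\Theta(u)<2$. Moreover there are $k\ge1$ and orthogonal projections $\pi_R$ of rank $k+1$ such that
\begin{equation}\label{piR}
R^{-2}G(Rx)-\frac c{2k}|\pi_Rx|^2\to0\qquad\text{locally uniformly as }R\to\infty .
\end{equation}
\end{proposition}

\begin{proof}
Lemma~\ref{flat} excludes the multiplicity one hyperplane. The cylinders have distinct Gaussian areas, all less than $2$. Hence all blow-downs are of the same type in Proposition~\ref{shrinkers}. If they are double hyperplanes, $u$ is collapsed. Otherwise they are cylinders $|\pi x|^2=-2kt$, and they are empty for $t>0$. The uniform convergence of $U_j$ outside the support gives \eqref{piR}.
\end{proof}

\section{The transition layer near a smooth limit}\label{sec:layer}

\subsection{A maximum principle off the nodal set}

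\begin{lemma}\label{side}
Let $u$ solve \eqref{TW} in $B=B_\rho(X_0)$, with $|u|\le1$, $|\nabla u|\le C_0$, and $|\nabla u|\ge1/C_0$ on $\{|u|\le\frac12\}$. There are $\kappa,C>0$, independent of $\rho$, such that with $\omega=e^{-\kappa|X-X_0|}$ every $\chi\in C^2(\overline B)$ satisfies
\[
\chi(X_0)\le C\Big(\sup_{\Gamma\cap B}\omega\chi_++\sup_B\omega(L\chi)_-+\sup_{\partial B}\omega\chi_+\Big).
\]
This remains true after a small bounded change in the potential of $L$.
\end{lemma}

\begin{proof}
Outside $\Gamma$,
\[
L(|u|-\eta u^2)=-2|u|^3-\eta(2|\nabla u|^2-u^2-u^4).
\]
For small $\eta$ this is at most a negative constant. For $\eta'$ and $\kappa$ smaller still, $(\eta'+|u|-\eta u^2)\cosh(\kappa|X-X_0|)$ is thus a strict supersolution outside $\Gamma$, with size and margin comparable to $1/\omega$. Compare $\chi$ with a multiple of it. (A similar supersolution appears in \cite{LS}.)
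\end{proof}

\subsection{Second order convergence}

The theorem of \cite{NW} assumes Modica's inequality, which we will not have in bounded cylinders. We derive the local statement that we need from Lemma~\ref{flat}. Step 3 below is a one-layer version of the argument of Wang and Wei \cite{WW}. We write $d$ for the signed distance to $\Gamma$, positive where $u>0$.

\begin{proposition}\label{regular}
Suppose a limit flow is smooth with multiplicity one in an open space-time set $\cO$. Then, locally in $\cO$, the nodal sets of $U_j$ are single graphs over it. They are bounded in the parabolic space $C^{2,1/2}$ and converge to it; in particular $cR_j\nu_z\to H$. Moreover
\begin{equation}\label{second}
|\nabla A|+|A(e_z^\top,\cdot)|=o(R_j^{-1}),\qquad u_j-g(d)=O(R_j^{-7/4})\ \text{ in }C^2(\{|d|\le\log^2R_j\}).
\end{equation}
At all scales $1\ll\rho_j\ll R_j$, the rescalings about nodal points converge to static multiplicity one hyperplanes.
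\end{proposition}

\begin{proof}
Let $Y_j$ be points with $|u_j(Y_j)|\le0.9$ whose rescaled positions converge in $\cO$.

\emph{1. Intermediate scales.} Let $\Theta_j(\rho)$ be \eqref{gauss} centered at $Y_j$, with the integral restricted to $|X|<\theta R_j$ for a small $\theta$. Fix a small $\tau>0$. For small $\theta'$ we have $\Theta_j(\rho)<1+\tau$ whenever $\rho\le\theta'R_j$ is comparable to $R_j$.

Suppose $\Theta_j(\rho_j)\ge1+\tau$ with $1\ll\rho_j\ll R_j$. Increase $\rho_j$ to the last scale below $\theta'R_j$ with this property; still $\rho_j\ll R_j$. The limit flow at scale $\rho_j$ has Gaussian ratio $1+\tau$ at scale one, and at most $1+\tau$ at larger scales. By Huisken's formula it is a shrinker of Gaussian area $1+\tau$ for $t<-1$. For small $\tau$, Brakke's theorem excludes this.

So every limit at an intermediate scale has Gaussian ratios at most one about the origin, which lies in its support. It is a multiplicity one hyperplane, and it is static by the proof of Lemma~\ref{limitprops}(c).

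\emph{2. The unit scale.} By Step 1 and Lemma~\ref{flat}, every limit of $u_j(Y_j+\cdot)$ has the form $g(\mathbf e\cdot x+a)$. Hence Lemma~\ref{side} applies, $|A|+\nu_z\to0$ on $\Gamma$, and $u_j-g(d)\to0$ uniformly. Also $1-|u_j|$ decays exponentially in $|d|$.

\emph{3. The equation of the interface.} Suppose that $\Gamma$ is a single sheet with $|A|+\nu_z\le C/\ell$ in a ball of radius comparable to $\ell\to\infty$. Put $v=u-g(d)$ and $F=c\nu_z-H$. Then $v=0$ on $\Gamma$ and
\[
Lv=-g'(d)(\Delta d+c\,d_z)+O(v^2).
\]
Lemma~\ref{side} gives $v=O(1/\ell)$ in a smaller ball. Thus, on unit balls centered on $\Gamma$, $u$ differs by $O(1/\ell)$ from an exact solution $g(\mathbf e\cdot x+a)$. By elliptic estimates, all derivatives of $A$ are $O(1/\ell)$.

Take Fermi coordinates $(y,s)$ about a point of $\Gamma$, with $|y|,|s|\le2\log^2\ell$ and the $y_N$-axis along $e_z^\top$. The remaining estimates in this step hold with all derivatives, up to powers of $\log\ell$. We have $v=O(1/\ell)$, and so
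\[
L_0v=-g'(s)F(y)+O(\ell^{-2}),\qquad L_0=\partial_s^2+f'(g(s))+\Delta_y+c\,\partial_{y_N}.
\]
Since $v$ decays exponentially in $s$, we may cut it off at no cost. Write $v=a(y)g'(s)+v^\perp$ with $\int v^\perp g'\,ds=0$. The operator $-\partial_s^2-f'(g)$ is at least $\frac32$ on the orthogonal complement of $g'$. Therefore $m(y)=\int(v^\perp)^2ds$ satisfies
\begin{equation}\label{gap}
\Delta m+c\,\partial_{y_N}m\ge2m-O(\ell^{-4}).
\end{equation}
Comparison with $\cosh(\kappa|y|)$ and elliptic estimates give $v^\perp=O(\ell^{-2})$ for $|y|\le1$. Since $v(y,0)=0$, also $a=O(\ell^{-2})$. The equation then gives $F=O(\ell^{-2})$. Absorbing the logarithms, $v$, $F$ and their derivatives are $O(\ell^{-7/4})$.

After parabolic rescaling by $\ell$, the nodal set thus moves by mean curvature up to the error $\ell F$. This error is $O(\ell^{-1/4})$ in the parabolic $C^{0,1/2}$ norm. Schauder estimates give a uniform $C^{2,1/2}$ bound.

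\emph{4. Conclusion.} Suppose $R_j(|A|+\nu_z)$ is not locally bounded. Point selection gives nodal points at which $|A|+\nu_z=1/\ell_j$ with $\ell_j\ll R_j$, while $|A|+\nu_z\le2/\ell_j$ on parabolic neighborhoods of size much larger than $\ell_j$. By Step 2, $\ell_j\to\infty$, and each sheet of $\Gamma$ carries unit density. By Step 1 there is only one sheet, and it converges to a static hyperplane. By Step 3 its curvature and speed converge as well, a contradiction.

We may therefore apply Step 3 with $\ell=R_j$. The bound on $\nabla A$ follows by interpolation between the H\"older estimate for $A$ and $\nabla^2A=O(1/R_j)$. The bound on $A(e_z^\top,\cdot)$ holds because the limit is independent of $z$.
\end{proof}

\subsection{The linearized equation}

The \emph{trace} of a function $\phi$ is $\varphi=\phi/|\nabla u|$ on $\Gamma$. For example, the trace of $u_z$ is $\nu_z$. On a smooth flow we put
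\[
\cJ=\Delta+|A|^2-\partial_t ,
\]
where $\partial_t$ is the normal time derivative. In the next two lemmas we work in the setting of Proposition~\ref{regular}, with $L\phi_j=0$. All bounds are local in $\cO$, and $p$ is any fixed exponent.

\begin{lemma}\label{visc}
If $\phi_j\le R_j^p$ and $\varphi_j\le C$, then the upper relaxed limit of $\varphi_j$ is a viscosity subsolution of $\cJ\varphi=0$.
\end{lemma}

\begin{proof}
Otherwise a smooth $\zeta$ touches this limit strictly from above at a point where $\cJ\zeta=-2\beta<0$. Along a subsequence, after adding constants $o(1)$ to $\zeta$, we find $Y_j\in\Gamma$ such that $\varphi_j\le\zeta$ on $\Gamma\cap B_{\log^2R_j}(Y_j)$, with equality at $Y_j$.

Extend $\zeta$ from $\Gamma$ to be constant along normals, and put $\xi=\zeta\nabla d$. Since $L\partial_iu=0$,
\[
L(\xi\cdot\nabla u)=(\Delta\xi+c\,\xi_z)\cdot\nabla u+2\nabla\xi:\nabla^2u .
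\]
Insert $u=g(d)+O(R_j^{-7/4})$ and use \eqref{second}. This gives
\begin{align*}
L(\xi\cdot\nabla u)&=g'(d)\big(\Delta\zeta+c\,\zeta_z+|\nabla^2d|^2\zeta\big)+o(R_j^{-2})\\
&=R_j^{-2}\big(-2\beta g'(d)+o(1)\big).
\end{align*}
So $\chi=R_j^2(\phi_j-\xi\cdot\nabla u)$ satisfies $L\chi=2\beta g'(d)+o(1)$, $\chi\le0$ on $\Gamma$, and $\chi(Y_j)=0$. By Lemma~\ref{side}, $\chi\le o(1)$ in $B_1(Y_j)$. There $L\chi$ is bounded below by a positive constant. Comparison with a paraboloid in a small ball gives $\chi(Y_j)<0$, a contradiction.
\end{proof}

\begin{lemma}\label{compact}
If $|\phi_j|\le R_j^p$ and $|\varphi_j|\le C$, then a subsequence of $\varphi_j$ converges locally uniformly to a solution of $\cJ\varphi=0$.
\end{lemma}

\begin{proof}
By Lemma~\ref{visc} it suffices to prove equicontinuity. We use Simon's scaling method \cite{Sim}. Fix a set $Q=Q_{\theta R_j}(Y_j)$ on which the hypotheses hold. Let $D(X,Y)$ be the $\|\cdot\|$-distance from $\{X,Y\}$ to the complement of $Q$. We claim that
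\[
M_j=\sup_{X,Y\in\Gamma\cap Q}|\varphi_j(X)-\varphi_j(Y)|\Big(\frac{D(X,Y)}{1+\|X-Y\|}\Big)^{1/2}
\]
is bounded. If not, choose almost maximizing pairs $X_j',X_j''$. Put $\rho_j=1+\|X_j'-X_j''\|$, $D_j=D(X_j',X_j'')$ and $\omega_j=|\varphi_j(X_j')-\varphi_j(X_j'')|$. Then $\rho_j/D_j\to0$ and $\omega_j^{-1}=o((D_j/\rho_j)^{1/2})$. The function
\[
\tilde\phi_j=\omega_j^{-1}\big(\phi_j-\varphi_j(X_j')\,\nu(X_j')\cdot\nabla u_j\big)
\]
solves $L\tilde\phi_j=0$. Proposition~\ref{regular} gives $1-\nu\cdot\nu(X_j')\le C((1+\|X-X_j'\|)/R_j)^{1/2}$ on $\Gamma$. Hence
\[
|\tilde\varphi_j|\le C\big((1+\|X-X_j'\|)/\rho_j\big)^{1/2}\qquad\text{on }\Gamma\cap Q_{D_j/2}(X_j').
\]
Lemma~\ref{side} extends this bound to $\tilde\phi_j$, with exponential decay in $|d|$, up to an error $o(1)$.

If $\rho_j\to\infty$, rescale by $\rho_j$. The traces are equicontinuous by the choice of the pairs. By Lemma~\ref{visc} they converge to a nonconstant entire solution of the heat equation with sublinear growth. This is impossible.

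If $\rho_j$ is bounded, we get a solution of $L_0\tilde\phi=0$ with nonconstant trace, sublinear growth in $y$ and exponential decay in $s$. Inequality \eqref{gap}, now without error, gives $\tilde\phi=a(y)g'(s)$. Then $\Delta a+c\,\partial_{y_N}a=0$. The symbol of this operator vanishes only at the origin. So $a$ is a polynomial, hence constant, again a contradiction.
\end{proof}

\section{Rotational symmetry in dimensions at most seven}\label{sec:sym}

In this section $u$ is as in Proposition~\ref{blowdown}, and constants may depend on $u$. Since $\Theta(u)<2$, every nonempty self-similar limit flow of $u$ is a multiplicity one hyperplane or cylinder. We put
\[
\varrho=1/\nu_z\ge1\qquad\text{on }\Gamma .
\]

\subsection{The speed controls the geometry}

\begin{lemma}\label{noncollapse}
The wave has the following properties.
\begin{enumerate}
\item[(a)] $|\nabla u|\ge1/C$ on $\{|u|\le\frac12\}$.
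\item[(b)] If $\varrho(X_j)\to\infty$, every limit flow at scale $\varrho(X_j)$ about $X_j$ is smooth near the origin.
\item[(c)] $\varrho(X)\le C(\varrho(Y)+\|X-Y\|)$ for $X,Y\in\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose $|u(X_j)|\le\frac12$ and $u_z(X_j)\to0$. By Harnack's inequality, a limit of $u(X_j+\cdot)$ is independent of $z$. Its blow-down is a static self-similar limit flow, hence a multiplicity one hyperplane. By Lemma~\ref{flat} the limit is $g(\mathbf e\cdot x+a)$. This proves (a).

Let $r(X)$ be the largest $r$ such that $|A|+\nu_z\le1/r$ on $\Gamma\cap Q_r(X)$. Then $1/C\le r\le\varrho$, and $r$ is $1$-Lipschitz for $\|\cdot\|$. If $r(X_j)\to\infty$, the limit flow at this scale contains a sheet of bounded curvature and speed through the origin. Its tangent flow there is not a cylinder, so it is smooth near the origin by Lemma~\ref{limitprops}(c). Thus (b) and (c) follow once we show that $\varrho\le Cr$.

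Suppose $\varrho(X_j)/r(X_j)\to\infty$. By the first paragraph, $r(X_j)\to\infty$. The limit flow at scale $r(X_j)$ has $H=0$ at the origin. Let $I$ be the largest interval with right endpoint $0$ such that, for $t\in I$, the point $(0,t)$ is a smooth point of the flow with $H=0$.

Since $H\ge0$, the strong maximum principle shows that $I$ is open at its left end. Suppose that end is a finite time $t_1$. A tangent flow at $(0,t_1)$ is nonempty for positive times, so it is a hyperplane. Then $t_1\in I$, a contradiction. Hence $I=(-\infty,0]$.

The blow-down of this flow therefore contains the origin at time $-1$, and is a hyperplane. By monotonicity, the flow itself is a static hyperplane. Proposition~\ref{regular} now contradicts the maximality of $r(X_j)$.
\end{proof}

By (a), Lemma~\ref{side} holds in all of $\R^{N+1}$ for functions of polynomial growth. The next lemma also covers the regions where $\varrho$ is bounded, in which there is no sharp interface.

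\begin{lemma}\label{lyap}
There is $\eta>0$ such that no solution of $L\phi=0$ with polynomial growth satisfies, for some $X_0\in\Gamma$ and $\varrho_0=\varrho(X_0)$,
\[
\varphi(X_0)=-1,\qquad \varphi\le-1+\eta\,\nu_z\,\varrho_0\big(1+\|X-X_0\|/\varrho_0\big)^3\quad\text{on }\Gamma .
\]
\end{lemma}

\begin{proof}
Take counterexamples with $\eta\to0$. Lemma~\ref{side} gives $\phi\le C\varrho_0(1+\|X-X_0\|/\varrho_0)^3$ everywhere.

Suppose $\varrho_0\to\infty$. The limit flow at scale $\varrho_0$ is smooth near the origin, where $H=c$. The constant $-1$ touches the upper relaxed limit of $\varphi$ from above at the origin. Lemma~\ref{visc} gives $-|A|^2\ge0$ there, a contradiction.

Suppose $\varrho_0$ is bounded. Translate $X_0$ to the origin. By Harnack's inequality we may pass to limits $u$ and $\phi$, with $u_z>0$. We have
\[
L|\nabla u|=\frac{|\nabla^2u|^2-|\nabla|\nabla u||^2}{|\nabla u|}\ge0 .
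\]
So $\phi+|\nabla u|$ is a subsolution which is nonpositive on $\Gamma$ and vanishes at the origin. By Lemma~\ref{side} and the strong maximum principle, it vanishes identically. Then $L|\nabla u|=0$, and $\nu$ is constant. Thus $u$ is a planar monotone wave with $c>0$, which does not exist.
\end{proof}

\begin{lemma}[Non-concentration]\label{nonconc}
Let $R_j\to\infty$ define a blow-down. Let $L\phi_j=0$, with $\phi_j$ of polynomial growth, and put $\sigma_j=\phi_j/u_z$ on $\Gamma$. Suppose $|\sigma_j|\le C(1+\|X\|/R_j)^{9/4}$, and $\sigma_j\to0$ locally uniformly in the rescaled region $t<0$. Then $\sigma_j\to0$ uniformly on $\Gamma\cap Q_{R_j}(0)$.
\end{lemma}

\begin{proof}
Otherwise, up to sign and along a subsequence, $\sigma_j\ge4a>0$ somewhere in $Q_{R_j}(0)$. For a large constant $b$, let $X_j$ maximize
\[
\sigma_j-a(\|X\|/R_j)^3+\min(b\varrho/R_j,a)
\]
on $\Gamma$. Then $\sigma_j(X_j)\ge2a$, and $\|X_j\|\le CR_j$ with $C$ independent of $b$. So the rescaled points $X_j$ approach the singular set of the shrinking cylinder. By Lemma~\ref{noncollapse}(b), $\varrho_j:=\varrho(X_j)=o(R_j)$.

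Use maximality, the inequality $\min(s,a)\ge s-s^2/a$, and Lemma~\ref{noncollapse}(c). On $\Gamma$ they give
\[
\frac{R_j}b\big(\sigma_j-\sigma_j(X_j)\big)-\varrho_j\le-\varrho+\Big(\frac Cb+o(1)\Big)\varrho_j\Big(1+\frac{\|X-X_j\|}{\varrho_j}\Big)^3 .
\]
Multiply by $\nu_z$. The left side becomes the trace of a linear combination of $\phi_j$ and $u_z$, and it equals $-1$ at $X_j$. For large $b$ this contradicts Lemma~\ref{lyap}.
\end{proof}

\subsection{Improvement of approximate symmetries}

A \emph{rotation field} is $\Omega(x)=J(x-p)$, where $J$ generates the unit speed rotation of a two-plane in $\R^N$ and $p$ lies in that plane. The function $\Omega\cdot\nabla u$ solves the linearized equation. Set
\[
E(\Omega,R)=\sup_\Gamma\frac{|\Omega\cdot\nabla u|}{u_z\,R^2(1+\|X\|/R)^{9/4}} .
\]
This is finite, because $|\Omega\cdot\nabla u|/u_z\le|\Omega|\varrho$ and $\varrho\le C(1+\|X\|)$. We call $\Omega$ \emph{adapted at scale $R$} if $\pi_RJ-J$ has operator norm at most $\frac12$.

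\begin{proposition}\label{improve}
There are $\theta\in(0,1)$ and $\eps_0,R_0,C>0$ with the following property. Let $R\ge R_0$ and $0<\eps\le\eps_0$. Let $\Omega$ be adapted at scale $R$, with $E(\Omega,R)\le\eps$. Then $|p|\le R$, and there is a rotation field $\Omega'$, adapted at scale $\theta R$, with
\[
|J'-J|\le C\eps,\qquad E(\Omega',\theta R)\le\eps/2 .
\]
\end{proposition}

\begin{proof}
It suffices to verify the conclusion along a subsequence of any sequence with $R_j\to\infty$ and $\eps_j\to0$, with $\theta$ and $C$ independent of the sequence. Choose coordinates in which $\pi_{R_j}$ converges to the projection $\pi$ onto $x'\in\R^{k+1}$. Assume $J_j\to J$.

\emph{1. The limit of the fields.} If $|p_j|/R_j\to\infty$, then $\Omega_j/|p_j|$ tends to a constant unit field in the range of $J$, tangent to the cylinder. Adaptedness excludes this. So the rescaled fields converge to a field $J(x-p)$ tangent to the cylinder. Then $J$ commutes with $\pi$. Adaptedness gives $\pi J=J$, and so $p=0$. We may assume that $J$ rotates the $(x_1,x_2)$-plane.

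\emph{2. The limit of the defect.} Put $\sigma_j=\Omega_j\cdot\nabla u/(\eps_jR_j^2u_z)$. Apply Lemmas~\ref{side} and~\ref{compact} to $\Omega_j\cdot\nabla u/(\eps_jR_j)$, whose trace is $R_j\nu_z\sigma_j$. We get $\sigma_j\to\sigma$ locally uniformly for $t<0$, with $\cJ(H\sigma)=0$. In terms of $\omega\in\bS^k$ and $y=x''$, this reads
\[
\sigma_t=\Delta_y\sigma+\frac{1}{2k|t|}\Delta_\omega\sigma,\qquad |\sigma|\le C(1+|y|+|t|^{1/2})^{9/4}.
\]
The component of $\sigma$ of degree $l$ in $\omega$ is $|t|^{l(l+k-1)/2k}$ times a solution of the heat equation in $(y,t)$. Represent that solution by its values at time $-T$, and let $T\to\infty$. For $l\ge2$ the exponent is at least $1+\frac1k\ge\frac76>\frac98$, so the solution vanishes. For $l=1$ its second derivatives are $O(T^{-3/8})$, so it is affine in $y$ and independent of $t$.

By the divergence theorem, $\int_\Gamma\psi\,\Omega_j\cdot\nu=0$ for every compactly supported $\psi$ invariant under $\Omega_j$. In the limit, $\sigma$ has zero mean on every orbit of $J$. This removes the component $l=0$ and the harmonics $\omega_i$ with $i\ge3$. Hence
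\[
\sigma=|t|^{1/2}\sum_{i=1}^2\omega_i(a_i+b_i\cdot y),\qquad |a_i|+|b_i|\le C .
\]

\emph{3. Moving the axis.} Consider the Killing fields spanned by translations of the $(x_1,x_2)$-plane and by rotations mixing this plane with the variables $y$. Their normal components on the cylinder are exactly the functions $\sum_{i\le2}\omega_i(a_i+b_i\cdot y)$. The bracket with $Jx$ is invertible on this space. We may therefore conjugate the rescaled field $\Omega_j$ by a rigid motion of size at most $C\eps_j$, so that the new defect $\sigma_j'$ tends to zero for $t<0$.

We still have $|\sigma_j'|\le C(1+\|X\|/R_j)^{9/4}$. By Lemma~\ref{nonconc}, $\sigma'_j\to0$ uniformly in $Q_{R_j}(0)$. Consequently
\[
E(\Omega_j',\theta R_j)\le(C\theta^{1/4}+o(1))\eps_j .
\]
Choose $\theta$ with $C\theta^{1/4}\le\frac14$. Finally, $\Omega_j'$ is adapted because $\pi_{\theta R_j}\to\pi$ by \eqref{piR}.
\end{proof}

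\subsection{Proof of Theorem~\ref{thmA}}

Suppose $u$ is not collapsed. Choose $R_j\to\infty$ such that $\pi_{R_j}$ converges to the projection onto a subspace $P$. Let $J$ rotate a two-plane in $P$. Then $E(Jx,R_j)\to0$. Indeed, $Jx$ is tangent to the cylinder, $\varrho=o(R_j)$ at points approaching its singular set, and the defect grows at most quadratically.

Iterate Proposition~\ref{improve} until the scale lies in $[R_0,R_0/\theta)$. The total change in $J$ tends to zero with $j$, and so does the final value of $E$. The final centers are bounded. In the limit we find $p\in P$ with $J(x-p)\cdot\nabla u=0$ on $\Gamma$. By Lemma~\ref{side}, this holds everywhere.

The connected group of rigid motions of $P$ preserving $u$ therefore has all of $SO(P)$ as its linear parts. The orbit of the origin is connected and lies in a level set of $G|_P$. It is bounded, by \eqref{piR} at the scales $R_j$. So the group has a fixed point, which we take as origin. This proves $u=u(|x'|,x'',z)$.

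The range of any limit of $\pi_R$ is invariant under $SO(P)$. So it equals $P$ or is orthogonal to $P$. By \eqref{piR}, the set of these limits is connected. Hence $\pi_R$ converges to the projection onto $P$, which gives the expansion of $G$. \qed

\section{Existence of non-convex waves}\label{sec:exist}

Now $N=8$, $r=|x|$, and all objects are $O(4)\times O(4)$-invariant. Simons' cone $\cC=\{|x'|=|x''|\}$ is the leaf $S_0$ of a foliation of $\R^8$ by minimal hypersurfaces $S_\mu$, $\mu\in\R$ \cite{BDG}. For $\mu>0$, $S_\mu=\mu S_1$ lies in $\{|x'|>|x''|\}$, and $S_{-\mu}$ is its reflection. The \emph{positive side} of $S_\mu$ is the union of the leaves with smaller parameter.

We use the following result of Pacard and Wei \cite{PW}, with the ordering given in \cite[Section 2]{LWW}.

\emph{There is $\lambda_0$ and a continuous, strictly increasing family $w_\lambda$, $|\lambda|\ge\lambda_0$, of invariant solutions of $\Delta w+f(w)=0$ in $\R^8$. As the distance to $S_\lambda$ tends to infinity, $w_\lambda$ tends to $1$ on the positive side and to $-1$ on the other, uniformly in $\lambda$.}

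Sliding this family shows that a solution of $\Delta v+f(v)=0$ in a ball, with $|v|<1$, satisfies
\begin{equation}\label{slide}v\le w_{\lambda_0}\ \text{ if this holds on the boundary},\qquad v\ge w_{-\lambda_0}\ \text{ if this holds on the boundary}.
\end{equation}
We also use the following \emph{trapping principle}. If rescalings tend locally uniformly to $\pm1$ on the two sides of $\cC$, then the limit flow is $\cC$ with multiplicity one. This follows from \eqref{OM} and parity.

\subsection{Solutions in bounded cylinders}

Let $\lambda_0<\bar\lambda<R$. Let $b_s$, $s\in[-1,1]$, be a continuous increasing path from $w_{-\bar\lambda}$ to $w_{\bar\lambda}$, consisting of the $w_\lambda$ and of the convex combinations of $w_{\pm\lambda_0}$. Extend it to be constant for $s\ge1$ and for $s\le-1$. For $1\le\tau\le T\ll h$, solve \eqref{TW} in $B_R\times(-h,h)$ with boundary values $b_{z/\tau}(x)$.

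By the sliding method \cite{BN}, there is exactly one solution $u_\tau$ between $w_{-\bar\lambda}$ and $w_{\bar\lambda}$. It is invariant, strictly increasing in $z$, and continuous in $\tau$. It is admissible: in the proof of Lemma~\ref{adm}, slide first the $w_\lambda$ with $\lambda\ge\bar\lambda$, and then the translates of $u_\tau$. Sliding also gives
\[
u_T(x,z-2T)\le u_\tau(x,z)\le u_T(x,z+2T)
\]
wherever the terms are defined.

The function $\int_{B_R}u_T\,dx$ is monotone in $z$ and bounded. For large $h$ it is therefore almost constant on a long interval in $(T,h)$, and on another in $(-h,-T)$. By the last display, the same is true for all $u_\tau$ at once. Given $R$, $T$ and $\delta>0$, we can thus fix $h$ and heights $Z>T$ and $Z^-<-T$, at distance at least $R^3+T$ from $\pm h$ and $\pm T$, with the following properties for all $\tau$:
\begin{itemize}
\item for $|z-Z|\le R^3$, the integral $\int_{B_R}u_\tau\,dx$ varies by at most $1$, and $r\,\partial_zu_\tau<\delta$ in $B_{R/2}$;
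\item $u_\tau(\cdot,Z^-)\le w_{\lambda_0}+\frac14$.
\end{itemize}
The second property uses compactness and \eqref{slide}.

\subsection{Slow solutions and their geometry}

Fix a metric for weak convergence of measures. Call a point $(x,z)$ with $r\ge1/\eps$ \emph{static} if the following holds. In $\{\frac12<|x|<\frac32\}\times(-1,0)$, the space-time energy measure of the rescaling by $r$ about $(0,z)$ is within $\eps$ of that of a motionless multiplicity one leaf. Call the point \emph{conical} if the leaf can be taken to be $\cC$.

Consider static points with $|u|\le\frac12$ and $\eps\to0$. By Lemma~\ref{limitprops}(c), the limit flow is smooth in a full neighborhood of their limit. Hence, for small fixed $\eps$, the bounds of Proposition~\ref{regular} hold uniformly in $Q_{\kappa r}(X)$ at every such point $X$, with a fixed $\kappa>0$. In particular $u_z\le\nu_z\le2u_z$ on $\Gamma$ there.

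We use two barriers:
\[
\zeta_+=r^{-5/2}\Big(1+\beta\frac{r^4}{z^2}\Big)\Big(1+\frac z{\rho^2}\Big),\qquad
\zeta_-=r^{-3/2}\bigg(1-\Big(\frac14+\frac{\ell^2+|z-z_2|/(10c)}{r^2}\Big)^{1/2}\bigg).
\]
Here $\rho>0$, $\ell\ge0$ and $z_2$ are parameters. The constants $\beta$ and $C_1$ are fixed in Lemma~\ref{barriercalc}.

\begin{lemma}\label{barriers}
The following holds if $\eps$ is small. Let $X\in\Gamma$, and compare functions on $\Gamma\cap Q_{r/2}(X)$.
\begin{enumerate}
\item[(a)] Let $X$ be static with $z\ge r^{5/4}$. Suppose that $M\zeta_+$, with $M\ge1$, touches $\nu_z$ from above at $X$ in $\{z>0\}$. Then $C_1^{-1}\le r^2/z\le C_1$ and $z\ge\rho^2/C_1$ at $X$.
\item[(b)] If $X$ is conical, no positive multiple of $\zeta_-$ touches $\nu_z$ from below at $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take counterexamples with $\eps\to0$. In (a), apply Lemma~\ref{visc} to $u_z/(M\zeta_+(X))$, which is at most $Cr^{5/2}$. If $r^2/z$ is bounded, use the scale $r$. By Lemma~\ref{barriercalc}, the normalized barriers tend to a strict supersolution on a leaf, a contradiction. If $r^2/z\to\infty$, use the scale $\sqrt z\ge r^{5/8}$. The limit is then a hyperplane, and the barriers tend to a function of $t$ with positive derivative. This is again a contradiction.

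In (b), apply Lemma~\ref{visc} at scale $r$ to a negative multiple of $u_z$, and use Lemma~\ref{barriercalc}. The corner of $\zeta_-$ at $z=z_2$ is harmless, since a parabolic viscosity inequality may be tested using earlier times only.
\end{proof}

We fix such an $\eps$. Given $\delta$ and $\Lambda$, we say that $u=u_\tau$ is \emph{slow above} $z_0\in[Z^-,Z]$ if $u(\cdot,z_0)\ge\frac12$ in $\overline B_\Lambda$ and
\[
r\,u_z\le\delta\qquad\text{on }\{|u|\le\tfrac12,\ r\le R/2,\ z_0<z\le Z+R^3\}.
\]
We put $\mathfrak n(z)=\inf\{|x|:u(x,z)<\frac34\}$. In the statements below, heights lie between $Z^--R^2$ and $Z+R^{5/2}$.

\begin{lemma}\label{structure}
There is $K$ such that the following holds when $\delta\le1/K$, $\Lambda\ge K$ and $\bar\lambda\le R/K^2$. All points with $K\bar\lambda\le r\le R/2$ are conical. If $u$ is slow above $z_0$, then every point with $z\ge z_0$ and $\Lambda\le r\le R/2$ is static. Such a point is conical if $r>K\mathfrak n(z')$ for some $z'$ with $z_0\le z'\le z\le z'+10cr^2$.
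\end{lemma}

\begin{proof}
Take counterexamples $(x_j,z_j)$ with $K\to\infty$, and rescale about $(0,z_j)$ by any $\rho_j\in[|x_j|,R_j/2]$. If $\rho_j/\bar\lambda_j\to\infty$, the limit is $\cC$ by trapping. This proves the first assertion.

Otherwise $\rho_j/R_j\to0$, and the limit flow is entire. Consider a compact rescaled region in $\{t<0,\ x\ne0\}$. By \eqref{energy}, the corresponding part of $\{|u|\le\frac12\}$ has volume $O(\rho_j^9)$. So the integral of $u_z$ over it is $O(\delta_j\rho_j^8)=o(\rho_j^8)$. Every vertical line along which the phase changes contributes $1$ to this integral. Thus the phases do not move. By Lemma~\ref{limitprops}(b), $\mu_t$ is stationary and nonincreasing for $t<0$. By invariance, its tangent cone at infinity is an integer multiple of $\cC$.

Let $\vartheta_j(\rho)$ be the energy in $B_1\times(-2,-1)$ of the rescaling by $\rho$, normalized to equal $1$ for $\cC$. For each limit as above, the corresponding function $\vartheta$ is nondecreasing and tends to an integer as $\rho\to\infty$. Suppose $\vartheta_j(\rho_j)\ge a$ for some $a\in(1,2)$, and take $\rho_j$ maximal with this property. The limit then has $\vartheta\equiv a$ on $[1,\infty)$, which is impossible.

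Hence the limit at scale $|x_j|$ has multiplicity at most one at infinity. By Lemmas~\ref{leaves} and~\ref{limitprops}(c), it is empty or a motionless leaf. So the point is static. For the last assertion, center the rescaling at $(0,z_j')$. The support then contains the space-time origin, so the leaf is $\cC$.
\end{proof}

We fix $\delta\le\min(1/K,\beta/2)$, and then $\Lambda\gg\lambda_0$, large depending on $\delta$. From now on $\bar\lambda\le R/K^2$. Slowness and the conclusions of Lemma~\ref{structure} pass to locally uniform limits as $R\to\infty$. We include such limits among slow solutions, with $R=\infty$.

\begin{lemma}\label{cone}
Let $u_j$ be slow above $0$, after a vertical translation. Suppose that $\Lambda+\mathfrak n_j(0)\ll\rho_j\le R_j/2$. Then the limit flow at scale $\rho_j$ about the origin is $\cC$ with multiplicity one, for $t\le0$ and $r<\lim R_j/(2\rho_j)$.
\end{lemma}

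\begin{proof}
By Lemma~\ref{structure}, for $t\le0$ the limit is smooth and connected away from $x=0$. It satisfies $0\le rH\le2c\delta$, and it is close to $\cC$ where $|t|\le10r^2$.

Suppose $H>0$ somewhere. By the strong maximum principle, $H>0$ away from $x=0$ for all $t$ in an interval $[t_1,0]$, with $t_1<0$. Take $\zeta_-$ with $\ell=z_2=0$, where now $z=-ct$. It is positive only where $|t|<\frac{15}2r^2$. There $\cJ\zeta_->0$, by Lemma~\ref{barriercalc} and the smallness of $\eps$.

Fix a small $\rho$. On $\{\zeta_->0,\ r\le\rho,\ t\le-t'\}$, the minimum of $H/\zeta_-$ must be attained at $r=\rho$. It is therefore bounded below independently of $t'>0$. At points with $|t|=r^2$ this gives $H\ge C^{-1}r^{-3/2}$. As $r\to0$, this contradicts $rH\le2c\delta$.

So $H\equiv0$. The limit contains the origin, and Lemma~\ref{leaves} shows that it is $\cC$.
\end{proof}

\subsection{The interface cannot stall}

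A \emph{fast point} is a point with $|u|\le\frac12$, $\Lambda\le r\le R/2$ and $ru_z\ge\delta$.

\begin{proposition}\label{stall}
Let $u_j$ be slow above $0$, with a fast point at height $0$ and radius $r_j$. Let $a_j\to\infty$ with $a_j^5r_j=o(R_j)$. Then, for large $j$, each of the two sets
\[
\Sigma_j^\pm=\{a_j^{1/3}r_j\le r\le a_j^5r_j,\ \ 0\le\pm z\le(a_j^5r_j)^2\}
\]
contains a point which is not conical.
\end{proposition}

\begin{proof}
The constants implicit in $\gtrsim$ and $\lesssim$ may depend on $\delta$.

\emph{1. The motion originates at a large scale.} We use Harnack's inequality and the uniform $C^{2,1/2}$ bound near the fast point. They give a nodal point with $r\asymp r_j$, $z\asymp r_j^2$ and $\nu_z\gtrsim1/r_j$. Take $\zeta_+$ with $\rho=a_jr_j$, and let
\[
M_j=\sup\{\nu_z/\zeta_+:X\in\Gamma,\ r\le R_j/2,\ 0<z\le R_j^2\}.
\]
Then $M_j\gtrsim r_j^{3/2}$. We choose $\Lambda$ so large that this implies $M_j\ge1$. On the other hand, $\nu_z\le2\delta/r$ gives
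\[
\frac{\nu_z}{\zeta_+}\le\min\Big\{\frac{z^2}{r^{5/2}},\ \frac{C(a_jr_j)^2}{(r^2+z)^{1/4}}\Big\}.
\]
So the supremum is attained, at a point $Y_j$ where $z\ge r^{5/4}$ and $r^2+z\lesssim a_j^8r_j^2$. Write the height of $Y_j$ as $\rho_j^2$. By Lemma~\ref{barriers}(a), $r\asymp\rho_j$ at $Y_j$, and
\[
a_jr_j\lesssim\rho_j\lesssim a_j^4r_j,\qquad m_j:=\nu_z(Y_j)\gtrsim r_j^{3/2}\rho_j^{-5/2}.
\]

\emph{2. Propagation at that scale.} Fix a sign, and suppose that all points of $\Sigma_j^\pm$ are conical along a subsequence. Rescale by $\rho_j$ about the origin. The limit is $\cC$ for $t\le0$, by Lemma~\ref{cone}. If the sign is minus, it also remains smooth and close to $\cC$ for $t>0$, away from $x=0$.

Near $Y_j$ we have $\nu_z\lesssim m_j$, by the definition of $M_j$. By Lemma~\ref{compact}, the lower relaxed limit of $\nu_z/m_j$ is therefore positive on an open set at time $-1/c$. By Lemma~\ref{visc} it is a nonnegative supersolution. The strong maximum principle makes it positive at all later times under consideration. So for a fixed small $\kappa$,
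\[
\nu_z\gtrsim m_j\qquad\text{on }\Gamma\cap\{\kappa\rho_j\le r\le2\kappa\rho_j,\ \tfrac14\rho_j^2\le\pm z\le\tfrac34\rho_j^2\}.
\]

\emph{3. Propagation inwards.} Take $\zeta_-$ with $\ell=a_j^{1/3}r_j$ and $\frac13\rho_j^2\le\pm z_2\le\frac23\rho_j^2$. The set $\{\zeta_->0,\ r\le2\kappa\rho_j\}$ lies in $\Sigma_j^\pm$, and $|z-z_2|\le30c\kappa^2\rho_j^2\le\frac1{12}\rho_j^2$ on it. By Lemma~\ref{barriers}(b), the minimum of $\nu_z/\zeta_-$ over this part of $\Gamma$ is attained where $r\ge\kappa\rho_j$. Evaluating at $r=2\ell$ and $z=z_2$, we obtain
\[
\nu_z\gtrsim m_j(\rho_j/\ell)^{3/2}\gtrsim a_j^{-1/2}\rho_j^{-1}.
\]
In the $(|x'|,|x''|)$-quadrant, the nodal point on the circle $r=2\ell$ moves monotonically with $z_2$, at a rate at least $\nu_z$. It therefore travels a distance $\gtrsim a_j^{-1/2}\rho_j\gtrsim a_j^{1/2}r_j$. The quarter circle has length $\pi a_j^{1/3}r_j$, so this is a contradiction.
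\end{proof}

\subsection{The choice of the boundary speed}

Call $\tau$ \emph{subcritical} if $u_\tau$ has no fast point at any height $z\le Z$ for which $u_\tau(\cdot,z)\ge\frac12$ in $\overline B_\Lambda$. All such heights exceed $Z^-$. By compactness, the subcritical values form an open subset of $[1,T]$. When such heights exist, let $z_0$ be the least one. Then $\mathfrak n(z_0)\le\Lambda$.

\begin{lemma}\label{fastend}
Fix a small $\eps_1>0$ and let $\bar\lambda=\eps_1R$. For large $R$ and any $T$, the value $\tau=1$ is not subcritical.
\end{lemma}

\begin{proof}
Suppose it is subcritical along a sequence $R\to\infty$. We first find a limit flow at scale $R$ with three properties: it is stationary in $B_1$; it equals a leaf $S_\mu$ in $B_{1/2}$; and its lateral data converge to the two phases of a different leaf.

If $z_0$ exists, then $u$ is slow above $z_0$. By Lemma~\ref{cone}, the limit about $(0,z_0)$ is $\cC$ in $B_{1/2}$ for $t\le0$. Translate in time towards $-\infty$. The phases converge monotonically, so the new limit is stationary by Lemma~\ref{limitprops}(b). Its data correspond to $S_{\eps_1}$ or $S_{-\eps_1}$.

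If $z_0$ does not exist, take the limit about $(0,Z)$. It is stationary by the choice of $Z$, and it has one sheet near $r=\frac12$ by Lemma~\ref{structure}. So it is a leaf $S_\mu$ in $B_{1/2}$, by Lemma~\ref{leaves}. The origin is not interior to the positive phase, so $\mu\le0$. The data correspond to $S_{\eps_1}$.

In both cases, Proposition~\ref{shrinkers} and analytic continuation show that the limit contains $S_\mu\cap B_1$. Pick $\mathbf e\in S_\mu\cap\partial B_1$. Near $R\mathbf e$, on some interval $|z-z_1|\le R^2$, the lateral data are exponentially close to $1$ or to $-1$. Since the equation is odd, we may assume the latter. On $B_R\times\{|z-z_1|<R^2\}$ consider
\[
v_a=g\Big((2-a)R+\frac{(z-z_1)^2}{2cR^3}-|x+R\mathbf e|\Big)+\frac1{2R}.
\]
Using $|x+R\mathbf e|\le2R$ and $f'(g)=-2+3\sqrt2g'$, we find
\[
\Delta v_a+c\,\partial_zv_a+f(v_a)\le\frac{g'}R\Big(1-\frac72+\frac{3\sqrt2}2\Big)-\frac1R+O(R^{-2})<0 .
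\]
We have $v_{-1}>1$. For a small $a_0>0$ independent of $R$, we also have $v_a>u$ on the boundary whenever $a\le a_0$. Sliding in $a$ gives $u\le v_{a_0}$. So, during a time interval, the limit flow avoids a neighborhood of $\mathbf e$ in $B_1$. This is a contradiction.
\end{proof}

We now choose $\bar\lambda=\bar\lambda(R)\to\infty$, with $\bar\lambda/R\to0$ so slowly that Lemma~\ref{fastend} remains valid. By trapping and Proposition~\ref{regular}, fast points then satisfy
\begin{equation}\label{smallr}
r=O(\bar\lambda)=o(R).
\end{equation}

\begin{lemma}\label{slowend}
If $R$ is large, and $T$ is large depending on $R$, then $\tau=T$ is subcritical.
\end{lemma}

\begin{proof}
Suppose that, for a sequence $R\to\infty$, this fails for arbitrarily large $T$. Take the highest fast point violating the definition, and translate it to height $0$. Then $u$ is slow above $0$.

For fixed $R$, let $T\to\infty$. The limit is monotone in $B_R\times\R$ and has constant lateral data $b_s$. Its limits as $z\to\pm\infty$ solve the stationary equation with the same data. If $b_s\le w_{\lambda_0}$, then \eqref{slide} gives $u\le w_{\lambda_0}$, contradicting $u(\cdot,0)\ge\frac12$ in $B_\Lambda$. So $b_s\ge w_{\lambda_0}$, and \eqref{slide} gives $u\ge w_{-\lambda_0}$. We may therefore choose $T$ so that
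\[
u\ge w_{-\lambda_0}-1/R\qquad\text{for }z\ge-R^2 .
\]
By \eqref{smallr}, we can choose $a_j$ as in Proposition~\ref{stall}. Take any sequence of points $(x,z)\in\Sigma_j^-$, and rescale by $r$ about $(0,z)$. On the positive side of $\cC$ the rescalings tend to $1$, by the last display. On the other side they tend to $-1$, by Lemma~\ref{cone} and monotonicity in $z$. By trapping, all points of $\Sigma_j^-$ are conical for large $j$. This contradicts Proposition~\ref{stall}.
\end{proof}

\subsection{Proof of Theorem~\ref{thmB}}

For each large $R$, Lemmas~\ref{fastend} and~\ref{slowend} give a value $\tau$ which is not subcritical but is a limit of subcritical values. By continuity, $u_\tau$ is slow above $z_0$. It has a fast point of radius $r_*$ at a height $z_*\ge z_0$.

\emph{The fast point stays near the axis.} Suppose $r_*\to\infty$ as $R\to\infty$. If $(z_*-z_0)/r_*^2$ is bounded along a subsequence, Lemma~\ref{cone} shows that the limit at scale $r_*$ about $(0,z_0)$ is the static cone. Proposition~\ref{regular} then gives $r_*u_z\to0$ at the fast point, a contradiction.

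If $(z_*-z_0)/r_*^2\to\infty$, note that $\mathfrak n(z)\le r_*$ for $z\le z_*$. By Lemma~\ref{structure}, all points with $z_0\le z\le z_*$ and $Kr_*<r\le R/2$ are conical. This contradicts Proposition~\ref{stall} when $a_j\to\infty$ slowly.

Hence $r_*$ is bounded along a subsequence. Translate $z_*$ to $0$ and pass to the limit. We obtain an entire admissible solution $u$ which is slow above $0$ and has a fast point at height $0$. In particular $u_z>0$. By Lemma~\ref{cone}, its blow-down is $\cC$ with multiplicity one for $t\le0$. Interchanging $x'$ and $x''$ if necessary, the positive phase is $\{|x'|<|x''|\}$.

\emph{The limit as $z\to+\infty$.} Apply Proposition~\ref{stall} to the constant sequence $u$. Together with Lemma~\ref{structure}, it gives
\[
K\,\mathfrak n(a^{10}r_*^2)\ge a^{1/3}r_*\qquad\text{for all large }a .
\]
Thus $u(x,z)\ge\frac34$ whenever $z\ge C(1+|x|)^{30}$. The limit as $z\to+\infty$ is a stationary solution with values in $[\frac34,1]$, so it equals $1$.

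\emph{The limit as $z\to-\infty$.} Suppose this limit $u^-$ is not identically $-1$. It is nonconstant, since \eqref{energy} excludes the value $0$. So $0<\Theta(u^-)\le\Theta(u)$. Its blow-down is an invariant stationary cone, hence $\cC$ with multiplicity one. By parity one side of the cone is positive. Since $u^-\le u$, it is the side $|x'|<|x''|$.

Now $u$ is trapped between $u^-$ and $u(\cdot,0)$ for $z\le0$. So all points with $z\le0$ and $r$ large are conical. This contradicts Proposition~\ref{stall}.

Thus $u$ is a monotone wave with $G\le C(1+|x|)^{30}$. Its blow-down gives the stated behavior of $R^{-2}G(Rx)$, and the same behavior for every other level set. The point $e_1$ lies in $\{|x'|>|x''|\}$, and it is the midpoint of the two points $e_1\pm2e_5$ of $\{|x'|<|x''|\}$. So no level set is convex. This completes the proof of Theorem~\ref{thmB}. \qed

\appendix
\section{Invariant minimal hypersurfaces and the two barriers}\label{app}

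Parametrize the profile $(|x'|,|x''|)=r(\cos\theta,\sin\theta)$ by arclength, and let $\vartheta$ be the angle of its tangent. Put
\[
p=\frac{\sin\vartheta}{\cos\theta},\qquad q=\frac{\cos\vartheta}{\sin\theta},\qquad m=p-q,\qquad n=\sin(\vartheta-\theta)=p\cos^2\theta-q\sin^2\theta .
\]
Then $pq=1-mn$. The principal curvatures are $p/r$ and $-q/r$, three times each, and $\dot\vartheta$. Minimality reads
\begin{equation}\label{ODE}
r\dot\theta=n,\qquad r\dot\vartheta=-3m .
\end{equation}

\begin{lemma}\label{leaves}
An invariant stationary slice which consists of a single transversal sheet of multiplicity one near $\partial B_\rho$ coincides in $B_\rho$ with a leaf $S_\mu$.
\end{lemma}

\begin{proof}
By Proposition~\ref{shrinkers} and invariance, the slice is smooth away from the origin. Since $r$ has no local maximum on it, its profile is a single arc. The arc ends on an axis or at the origin.

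In the first case it meets the axis orthogonally. It then coincides with the leaf through the same point, since the equation determines the Taylor series of this analytic curve. In the second case the tangent cone at the origin is supported on $\cC$. So $(\theta,\vartheta)\to(\frac\pi4,\frac\pi4)$ along a sequence $r\to0$. This equilibrium of \eqref{ODE} is a sink for increasing $r$, with eigenvalues $-3$ and $-4$. Hence the solution is constant.
\end{proof}

\begin{lemma}\label{barriercalc}
Let $\cJ=\Delta+|A|^2+c\,\partial_z$ on a motionless leaf. There are $\beta,C_1>0$ such that, on every leaf and for $z>0$,
\[
\cJ\zeta_+\le-\tfrac1{16}r^{-9/2}(1+z/\rho^2)
\]
unless $C_1^{-1}\le r^2/z\le C_1$ and $z\ge\rho^2/C_1$. On $\cC$ we have $\cJ\zeta_-\ge\frac1{10}r^{-7/2}$ wherever $\zeta_-\ge0$, with one-sided derivatives at $z=z_2$.
\end{lemma}

\begin{proof}
By symmetry we may take $\mu\ge0$. We claim that $0\le m\le n$, which is equivalent to $\tan^2\theta\le q/p\le1$. On the cone this is clear. For $\mu>0$ it holds strictly at the axis, where $q/p=\frac34$. If $q/p=1$, then $\dot\vartheta=0<\dot\theta$, so $q/p=\cot\vartheta\cot\theta$ is decreasing. If $m=n$, then
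\[
r\,\big(\log(\cot\vartheta\cot^3\theta)\big)^{\textstyle\cdot}=\frac{3n}{\sin\theta\cos\theta}\Big(\frac1{pq}-1\Big)>0 .
\]
So neither bound can be reached, which proves the claim. It follows that
\[
r^2|A|^2=6-6mn+12m^2\le6+6n^2 .
\]
On a minimal hypersurface in $\R^8$, $\Delta r^{-a}=r^{-a-2}\big(a(a+2)(1-n^2)-7a\big)$. Therefore
\[
\cJ r^{-5/2}\le-\tfrac14r^{-9/2},\qquad |\cJ r^{3/2}|\le Cr^{-1/2}.
\]
With $y=r^2/z$ and $b=z/(\rho^2+z)\in(0,1)$, we obtain
\[
\frac{r^{9/2}\cJ\zeta_+}{1+z/\rho^2}\le-\frac14+C\beta y^2-c\beta y^3+cby\le-\frac18-\frac c2\beta y^3+cby ,
\]
provided $\beta$ is small. This is at most $-\frac1{16}$ if $y$ is small, if $y$ is large, or if $b$ is small.

Next write $\zeta_-=r^{-3/2}(1-s)$, so that $\frac12\le s\le1$ where $\zeta_-\ge0$. On $\cC$ we have $\Delta+|A|^2=\partial_r^2+6r^{-1}\partial_r+6r^{-2}$, and differentiation gives
\[
r^{7/2}(\Delta+|A|^2)\zeta_-=\frac34(1-s)+s\Big(1-\frac1{4s^2}\Big)^2\ge\frac15 .
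\]
For $s\le0.7$ the first term suffices. For $s\ge0.7$ the expression is a convex combination of two numbers larger than $\frac15$. Finally, $|c\,\partial_z\zeta_-|\le\frac1{10}r^{-7/2}$.
\end{proof}

\end{document}
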